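\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{C}{}[section]
\newtheorem{lemma}[C]{Lemma}
\newtheorem{theorem}[C]{Theorem}
\newtheorem{proposition}[C]{Proposition}
\newtheorem{corollary}[C]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[C]{Definition}
\theoremstyle{remark}
\newtheorem{example}[C]{Example}
\newcommand{\bfk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}

\title{Coideal subalgebras of small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all right coideal subalgebras of the small quantum group $\overline{U}_q(\g)$ of an arbitrary semisimple Lie algebra $\g$. The list is explicit and has no repetitions. The order of $q$ may be any odd integer larger than $2r+1$, where $r$ is the largest multiplicity of an edge of the Dynkin diagram; it must also be prime to $3$ if $r=3$. The bound $2r+1$ is sharp.
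\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quantum groups have few Hopf subalgebras, and the role of subgroups is played by coideal subalgebras. In finite dimension, the Hopf algebra is free over each of them \cite{Sk}. This paper determines all of them for Lusztig's small quantum group $\overline{U}_q(\g)$.

Shimizu and Sugitani \cite{SS} solved this problem for $\g=\mathfrak{sl}_2$. In higher rank, special classes are understood, mostly for generic $q$. Coideal subalgebras containing all grouplike elements were classified by Kharchenko and Lara Sagahon \cite{KS} in type $A$, by Heckenberger and Schneider \cite{HS} in the Borel part, and by Heckenberger and Kolb \cite{HK2} in $U_q(\g)$. Those of the Borel part whose Cartan part is a group algebra were classified in \cite{HK1}. Quantum symmetric pairs \cite{Le,Ko} and their generalizations \cite{BB,RV} form another class; see \cite{BS,SZ} for roots of unity. For generic $q$, Vocke \cite{Vo} described the leading terms of generators and treated $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$. The general problem is raised in \cite{HK2,LV}, and for roots of unity in \cite{SS}.

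Let $N$ be the order of $q$. Let $r\in\{0,1,2,3\}$ be the largest multiplicity of an edge of the Dynkin diagram of $\g$, with $r=0$ if there are no edges. Throughout, we assume
\begin{equation}\label{eq:hyp}
\text{$N$ is odd,}\qquad N>2r+1,\qquad \text{and $3\nmid N$ if $r=3$.}
\end{equation}
For $\mathfrak{sl}_2$, this is the hypothesis of \cite{SS}. Our main result (Theorem~\ref{thm:main}) writes every coideal subalgebra of $\overline{U}_q(\g)$ in exactly one way as
\[
e_w(\lambda')\,T_y^{-1}f_v(\lambda)(A_\D).
\]
Here $A_\D$ is a \emph{standard} coideal subalgebra, given by explicit generators. The element $y$ of the Weyl group is determined by $\D$ and $v$. The automorphisms $f_v(\lambda)$ and $e_w(\lambda')$ are products, along reduced words, of Lusztig automorphisms and conjugations by $q$-exponentials. The theorem assumes nothing about the grouplike elements of the coideal subalgebra, and no grading or triangular decomposition. The $q$-exponentials make this possible: at a root of unity they act on $\overline{U}_q(\g)$, and they exchange $K_i$ with $F_i+\lambda K_i$ up to a scalar.

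Several ideas come from earlier work. Lusztig automorphisms are used to move coideal subalgebras in \cite{HS,HK2}, and leading terms are used in \cite{Vo,SS}. The generators of $A_\D$, and the filtration argument for its dimension, are modelled on \cite{Le,Ko}. Conditions (D4), (D5) and (D6) below occur for generic $q$ in \cite{RV}, \cite{Le,Ko} and \cite{BB}, respectively. The products along reduced words imitate the Marsh--Rietsch parametrization of flag varieties \cite{MR}. The theory of Lagrangian subalgebras \cite{EL} suggested the form of the answer, but the proofs do not use it.

\subsection*{Organization of this paper}
Section~\ref{sec:pre} fixes notation and constructs the automorphisms. Section~\ref{sec:main} states the classification and gives examples. Section~\ref{sec:std} constructs and characterizes the standard coideal subalgebras. Section~\ref{sec:proof} reduces every coideal subalgebra to a unique standard one. Section~\ref{sec:rem} treats the dual Hopf algebra and the sharpness of \eqref{eq:hyp}.

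\section{Preliminaries}\label{sec:pre}

\subsection{Convention}
The field $\bfk$ is algebraically closed of characteristic zero. A coideal always means a right coideal. We write $(n)_\zeta=1+\zeta+\dots+\zeta^{n-1}$.

Let $(a_{ij})_{i,j\in I}$, $\Pi=\{\alpha_i\}$, $\Phi$, $Q$ and $W$ be the Cartan matrix, simple roots, roots, root lattice and Weyl group of $\g$. Short roots in each simple factor satisfy $(\alpha,\alpha)=2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. Put $\Phi(w)=\{\gamma>0\mid w^{-1}\gamma<0\}$. For $Y\subset I$, let $\Phi_Y^+$ be the set of positive roots supported on $Y$, and let $W^Y=\{v\mid vs_j>v\text{ for all }j\in Y\}$.

Let $\Gamma=\{K_\mu\}\cong Q/NQ$ and $K_i=K_{\alpha_i}$. For a subgroup $G\subset\Gamma$, we write $\mu\in G$ if $K_\mu\in G$. We write $\mu\perp G$ if $(\mu,\nu)\equiv0\pmod N$ for all $\nu\in G$.

\begin{lemma}\label{lem:num}
Let $G$ be a subgroup of $\Gamma$.
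\begin{enumerate}
\item[(a)] If $\beta,\gamma$ are roots with $\beta-\gamma\in G$ and $\beta-\gamma\perp G$, then $\beta=\gamma$.
\item[(b)] Two inner products of roots that are congruent modulo $N$ are equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the non-zero integers of the form $(\beta-\gamma,\beta-\gamma)$ or $(\beta,\gamma)-(\beta',\gamma')$, where all four letters are roots. By inspection of rank two, the odd part of such an integer has absolute value at most $1,3,5,9$ for $r=0,1,2,3$, respectively. By \eqref{eq:hyp}, it is not divisible by $N$.
\end{proof}

Note also that $(\alpha_i,\alpha_i)$ is invertible modulo $N$.

\subsection{The Hopf algebra $\overline{U}_q(\g)$}
We use \cite{Lu90,Lu,Ja} as general references and write $U=\overline{U}_q(\g)$. It is generated by $\Gamma$ and elements $E_i,F_i$. \emph{Our $F_i$ is $(q_i-q_i^{-1})K_i$ times the usual generator}; it is called $\tilde F$ in \cite{SS}. Thus
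\begin{gather*}
K_\mu E_i=q^{(\mu,\alpha_i)}E_iK_\mu,\qquad K_\mu F_i=q^{-(\mu,\alpha_i)}F_iK_\mu,\\
F_iE_j-q^{(\alpha_i,\alpha_j)}E_jF_i=\delta_{ij}(1-K_i^2),\\
\Delta(E_i)=E_i\otimes K_i+1\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i+1\otimes F_i.
\end{gather*}
Let $U^+=\langle E_i\rangle$, $U^-=\langle F_i\rangle$, $U^{\ge0}=\bfk\Gamma\,U^+$ and $U^{\le0}=\bfk\Gamma\,U^-$. The algebra $U$ is $Q$-graded, and $U^\pm_\mu$ denotes the part of $U^\pm$ of weight $\pm\mu$. For $Y\subset I$, put $U_Y^-=\langle F_j\mid j\in Y\rangle$ and $P_Y=U^{\ge0}U_Y^-$. We abbreviate $P_{\{i\}}$ to $P_i$.

The defining relations of $U_Y^-$ are the $N$-th powers of the root vectors and the Serre polynomials
\[
p_{ij}=\sum_{l=0}^m(-1)^l\begin{bmatrix}m\\ l\end{bmatrix}_{q_i}F_i^{m-l}F_jF_i^l\qquad(i\ne j,\ m=1-a_{ij}).
\]
For $f\in U^-_\mu$, define $\partial_jf$ and $\partial'_jf$ by requiring that the corresponding components of $\Delta(f)$ be $\partial_jf\otimes K_{\mu-\alpha_j}F_j$ and $F_j\otimes K_j\partial_j'f$. Since $U^-$ is a Nichols algebra \cite{Mu}, a non-zero $f$ with $\mu\ne0$ has some $\partial_jf\ne0$ and some $\partial_j'f\ne0$. By \cite[6.17]{Ja},
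\begin{equation}\label{eq:comm}
fE_j-q^{(\mu,\alpha_j)}E_jf\in\bfk^\times\partial_jf+\bfk^\times K_j^2\,\partial'_jf.
\end{equation}

Let $T_i$ be Lusztig's automorphism $T'_{i,-1}$, the inverse of the one in \cite{Ja}. It preserves $P_i$ and satisfies $T_i(K_\mu)=K_{s_i\mu}$ and $T_i(F_i)\in\bfk^\times E_i$. If $w\alpha_i=\alpha_j$, then $T_w$ maps $E_i,F_i,K_i$ to $E_j,F_j,K_j$.

Interchanging $E_i$ with $F_i$, $T_i$ with $T_i^{-1}$, and $q$ with $q^{-1}$ turns each statement below into its \emph{mirror image}, which has the same proof.

For a reduced word $w=s_{i_1}\cdots s_{i_\ell}$, let $U^+[w]$ be the algebra generated by the root vectors $T_{i_1}\cdots T_{i_{k-1}}(E_{i_k})$. It depends only on $w$. The ordered monomials in these vectors with exponents $<N$ form a basis. In particular, $E_i\in U^+[w]$ if and only if $s_iw<w$. The mirror image $U^-[w]$ satisfies $T_w^{-1}(U^+[w])=U^-[w^{-1}]$.

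Let $x\in U^+[u]$ have weight $\nu$. If $\gamma=u\alpha_k>0$, write $E_\gamma=T_u(E_k)$. The Levendorskii--Soibelman relations \cite{LS} give
\begin{align}
E_\gamma x-q^{(\gamma,\nu)}xE_\gamma&\in U^+[u],\label{eq:LS1}\\
F_jx-q^{(\alpha_j,\nu)}xF_j&\in U^+[u]\qquad\text{if }s_ju>u.\label{eq:LS2}
\end{align}
The second is obtained by applying $T_j^{-1}$ to the relations in $U^+[s_ju]$.

\subsection{Two kinds of automorphisms}

\begin{lemma}\label{lem:T}
A subalgebra $B$ containing $E_i$ is a coideal if and only if $T_i^{-1}(B)$ is a coideal.
\end{lemma}
\begin{proof}
For our comultiplication, \cite[37.3.2]{Lu} gives an invertible $R\in\langle E_i\rangle\otimes U$ with $\Delta(T_i^{-1}a)=(T_i^{-1}\otimes T_i^{-1})(R\,\Delta(a)R^{-1})$ for all $a$. The element $R$ is the rank one quasi-$R$-matrix, whose terms of degree $\ge N$ vanish. Conjugation by $R$ preserves $B\otimes U$.
\end{proof}

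Since $T_i^{-1}(U^+[s_iu])=\langle F_i,U^+[u]\rangle$ for $s_iu>u$, induction shows that every $U^+[w]$ is a coideal subalgebra. Comparing weights in $U^+[us_k]$, we get
\begin{equation}\label{eq:DeltaE}
\Delta(E_\gamma)\in E_\gamma\otimes K_\gamma+U^+[u]\otimes U\qquad(\gamma=u\alpha_k>0).
\end{equation}

Let $\mathbf U\supset U$ be Lusztig's divided power algebra at $q$, with $K_i^N=1$. The subalgebra $U$ is the Hopf kernel of the quantum Frobenius map. Hence it is stable under the adjoint action $a\triangleleft h=S(h_{(1)})ah_{(2)}$ of $\mathbf U$.

Fix $i$ and put $K=K_i$, $\zeta=q_i^2$ and $\xi=F_iK^{-1}$. The divided powers $\xi^{(n)}=\xi^n/(n)_\zeta!$ are defined in $\mathbf U$. By the $q$-binomial formula, the formal series $g=g(t)=\sum_nt^n\xi^{(n)}$ satisfies
\begin{equation}\label{eq:Deltag}
\Delta(g)=(g\otimes1)\sum_nt^nK^{-n}\otimes\xi^{(n)}.
\end{equation}
The identity $ah=h_{(1)}(a\triangleleft h_{(2)})$ then gives
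\begin{equation}\label{eq:conj}
g^{-1}ag=\sum_nt^nK^{-n}(a\triangleleft\xi^{(n)})\qquad(a\in U).
\end{equation}
The $n$-th term lowers weights by $n\alpha_i$, so the sum is finite. Thus conjugation by $g$ is a unipotent automorphism of $U[t]$, and $t$ can be specialized.

\begin{definition}
For $\lambda\in\bfk^\times$, let $f_i(\lambda)$ be the automorphism $a\mapsto gag^{-1}$ of $U$ at $t=\lambda^{-1}(1-\zeta^{-1})^{-1}$. Put $f_i(0)=T_i^{-1}$. Let $e_i(\lambda)$ be the mirror image of $f_i(\lambda)$; it uses $\xi=E_iK_i^{-1}$ and $\zeta=q_i^{-2}$, and $e_i(0)=T_i$.
\end{definition}

\begin{lemma}\label{lem:f}
Let $\lambda\ne0$ and $f=f_i(\lambda)$. Let $B$ be a subalgebra containing $K_i$.
\begin{enumerate}
\item[(a)] $f(K_i)=K_i+\lambda^{-1}F_i$, and $f(K_\mu)=K_\mu$ if $(\mu,\alpha_i)\equiv0\pmod N$.
\item[(b)] $B$ is a coideal if and only if $f(B)$ is a coideal.
\item[(c)] $f$ preserves $P_i$. It preserves $T_u(U^{\le0})$ if $s_iu>u$.
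\item[(d)] Let $V=U^+[u]$ with $s_iu>u$, or $V=U^-[z]$ with $\alpha_i\in z\Pi$. Then $V\subset B$ if and only if $V\subset f(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $K^{-1}g(t)K=g(\zeta t)=(1+(\zeta-1)t\xi)g(t)$. Hence $gKg^{-1}=K+(1-\zeta^{-1})tF_i$. If $(\mu,\alpha_i)\equiv0$, then $K_\mu$ commutes with $g$.

(b) Let $\pi_n\in\bfk\langle K\rangle$ be the primitive idempotent with $K^{-1}\pi_n=\zeta^n\pi_n$, and put $\Omega=\sum_{n=0}^{N-1}\pi_n\otimes K^n$. Then \eqref{eq:Deltag} reads $\Delta(g)=(g\otimes1)\Omega^{-1}(1\otimes g)\Omega$. This gives an identity that is polynomial in $t$, and hence
\[
\Delta\circ f=(f\otimes\id)\circ\mathrm{Ad}(\Omega)^{-1}\circ(\id\otimes f)\circ\mathrm{Ad}(\Omega)\circ\Delta.
\]
The three middle factors map $B\otimes U$ onto itself.

(c) The map $f$ preserves the intersection of $U$ with any subalgebra of $\mathbf U$ containing all $\xi^{(n)}$. Apply this to the divided power version of $P_i$ and to $T_u(\mathbf U^{\le0})$.

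(d) We have $a\triangleleft\xi=-\zeta^{-1}\ad_i(a)$, where
\begin{equation}\label{eq:ad}
\ad_i(a)=F_ia-K_iaK_i^{-1}F_i.
\end{equation}
By \eqref{eq:LS2}, or by the mirror image of \eqref{eq:LS1}, $V$ is stable under $\ad_i$. The same holds for generic $q$. By the PBW theorem for Lusztig's integral form, the divided power version of $V$ in $\mathbf U$ is therefore stable under all $\triangleleft\,\xi^{(n)}$. So is its intersection $V$ with $U$.

For a weight vector $a\in V$, \eqref{eq:conj} now gives $f^{-1}(a)=a+\sum_{n\ge1}K^{-n}a_n$, with $a_n\in V$ of lower weight. Hence $V\subset B$ implies $f^{-1}(V)\subset B$. The converse follows by induction on the weight.
\end{proof}

The following facts hold for all $\lambda,\lambda'\in\bfk$, by the definitions and the braid relations. If $a_{ij}=0$, then $f_i(\lambda)$ fixes $E_j,F_j,K_j$ and commutes with $f_j(\lambda')$. Moreover,
\begin{equation}\label{eq:transport}
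T_{z^{-1}}\,f_i(\lambda)=f_k(\lambda)\,T_{z^{-1}}\qquad\text{if }z\alpha_k=\alpha_i.
\end{equation}

\section{Coideal subalgebras of $\overline{U}_q(\g)$}\label{sec:main}

\subsection{Standard coideal subalgebras}
For $u\in W$ and a subgroup $G\subset\Gamma$, put $C(u,G)=\bfk G\,U^+[u]$.

\begin{definition}
Consider a tuple $\D=(u,G,Y,(\beta_j)_{j\in Y},(c_j,t_j)_{j\in Y\setminus X})$. Here $u\in W$, $G\subset\Gamma$ is a subgroup, $Y\subset I$, $\beta_j\in u\Pi$, and $X=\{j\in Y\mid\beta_j<0\}$. We call $\D$ a \emph{standard datum} if the following hold.
\begin{itemize}
\item[(D1)] $\beta_j=-\alpha_j$ for $j\in X$, and $s_ju>u$ for $j\in Y\setminus X$.
\item[(D2)] $\alpha_j-\beta_j\in G$ and $\alpha_j+\beta_j\perp G$ for all $j\in Y$.
\item[(D3)] $c_j\in\bfk^\times$ and $t_j\in\bfk$, with $t_j=0$ unless $\beta_j=\alpha_j$.
\item[(D4)] There are no $i\in Y\setminus X$ and $j\in X$ with $a_{ij}=-1$ and $\beta_i=\alpha_i+\alpha_j$.
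\item[(D5)] If $a_{ij}=0$, $\beta_i=\alpha_j$ and $\beta_j=\alpha_i$, then $c_i=c_j$.
\item[(D6)] If $a_{ij}$ is odd, $\beta_i=\alpha_i$ and $\beta_j=\alpha_j$, then
\[
t_j\prod_{\substack{1\le n\le-a_{ij}\\ n\text{ odd}}}\bigl((1-q_i^2)t_i^2-(2+q_i^n+q_i^{-n})c_i\bigr)=0.
\]
\end{itemize}
Let $A_\D$ be the algebra generated by $C(u,G)$ and the elements
\[
B_j=F_j\quad(j\in X),\qquad B_j=F_j+c_jK_{\alpha_j-\beta_j}E_{\beta_j}+t_jK_j\quad(j\in Y\setminus X),
\]
where $E_{\beta_j}=T_u(E_k)$ for $\beta_j=u\alpha_k$.
\end{definition}

Let $\R(u,G)$ be the set of coideal subalgebras $A$ with $A\cap U^{\ge0}=C(u,G)$. Let $\R$ be the union of these sets. For $A\in\R(u,G)$, put
\[
J(A)=\{i\in I\mid s_iu>u,\text{ and }F_i+\lambda K_i\in A\text{ for some }\lambda\in\bfk\}.
\]

\begin{theorem}\label{thm:std}
The map $\D\mapsto A_\D$ is a bijection from the set of standard data onto $\{A\in\R\mid J(A)=\emptyset\}$. We have $A_\D\in\R(u,G)$ and $\dim A_\D=|G|\,N^{\ell(u)+|\Phi_Y^+|}$.
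\end{theorem}

\subsection{The classification}
Let $G_{[i]}$ be the centralizer of $E_i$ in $G$. Define a partial operation on pairs $(u,G)$ by
\[
s_i\star(u,G)=\begin{cases}
(s_iu,\,s_iG)&\text{if }s_iu<u,\\
(u,\,G_{[i]})&\text{if }s_iu>u\text{ and }K_i\in G.
\end{cases}
\]
It is undefined otherwise. We call a step of the second kind \emph{marked}.

Fix one reduced word $v=s_{i_1}\cdots s_{i_\ell}$ for each $v\in W$. Put
\[
v\star(u,G)=s_{i_1}\star(\cdots\star(s_{i_\ell}\star(u,G)))
\]
whenever every step is defined. Let $Z(v,u)$ be the torus of all $\lambda\in\bfk^\ell$ such that $\lambda_k\ne0$ exactly when the step $s_{i_k}$ is marked. For $\lambda\in\bfk^\ell$, put
\[
f_v(\lambda)=f_{i_1}(\lambda_1)\cdots f_{i_\ell}(\lambda_\ell),\qquad
e_v(\lambda)=e_{i_1}(\lambda_1)\cdots e_{i_\ell}(\lambda_\ell).
\]

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hyp}. Consider the tuples $(\D,v,\lambda,w,\lambda')$ such that:
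\begin{enumerate}
\item $\D=(u,G,Y,\dots)$ is a standard datum;
\item $v\in W^Y$, the pair $(y,H):=v\star(u,G)$ is defined, and $\lambda\in Z(v,u)$;
\item $w\in W$, the pair $w\star(y^{-1},y^{-1}H)$ is defined and has the form $(1,H')$, and $\lambda'\in Z(w,y^{-1})$.
\end{enumerate}
Then
\[
(\D,v,\lambda,w,\lambda')\longmapsto A=e_w(\lambda')\,T_y^{-1}f_v(\lambda)(A_\D)
\]
is a bijection from the set of these tuples onto the set of all right coideal subalgebras of $\overline{U}_q(\g)$. Moreover, $A\cap\Gamma=H'$, and $A\cong A_\D$ as algebras.
\end{theorem}

\subsection{Examples}

\begin{example}
For $\g=\mathfrak{sl}_2$, the theorem gives the following table, where $\lambda,\lambda',c\ne0$.
\[
\begin{array}{c|c|c|c|c}
A_\D&v&w&\text{condition}&A\\ \hline
\bfk G&1&1&&\bfk G\\
\bfk G&1&s&G=\Gamma&\langle E+\lambda'K\rangle\\
\bfk G&s&1&G=\Gamma&\langle F+\lambda K\rangle\\
\langle G,E\rangle&1&s&&\langle G,E\rangle\\
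\langle G,E\rangle&s&1&&\langle G,F\rangle\\
\langle G,E\rangle&s&s&G=\Gamma&e_1(\lambda')\langle K,F\rangle\\
\langle F+cE+tK\rangle&1&1&&A_\D\\
U&1&s&&U
\end{array}
\]
This is the list of \cite{SS}. The sixth row is their family $\langle E+\lambda'K,F+\mu K\rangle$ with $(1-q^2)\lambda'\mu=1$.
\end{example}

\begin{example}
Let $\g=\mathfrak{sl}_3$. Up to the diagram symmetry, the standard data with $Y\ne\emptyset$ are as follows, with $G$ subject to (D2) and the scalars to (D3).
\begin{itemize}
\item $Y=X=\{1\}$, and $u=s_1$ or $u=s_1s_2s_1$.
\item $Y=\{1\}$, $X=\emptyset$, and $(u,\beta_1)$ is one of $(1,\alpha_1)$, $(1,\alpha_2)$, $(s_2,\alpha_1+\alpha_2)$, $(s_2s_1,\alpha_1)$.
\item $Y=I$, $X=\emptyset$, $u=1$, and $(\beta_1,\beta_2)=(\alpha_2,\alpha_1)$.
\item $Y=I$, $X=\emptyset$, $u=1$, and $(\beta_1,\beta_2)=(\alpha_1,\alpha_2)$, subject to (D6).
\item $Y=X=I$, which gives $U$.
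\end{itemize}
The case $Y=I$, $X=\{1\}$ is excluded by (D4).
\end{example}

\begin{example}
We have $A\supset\Gamma$ exactly when $G=\Gamma$ and no step is marked. Then $Y=X$ and $w=y$. So these algebras correspond to triples $(u,X,v)$ with $-\alpha_j\in u\Pi$ for $j\in X$, $v\in W^X$, and $\ell(vu)=\ell(u)-\ell(v)$. In types $A_2$, $B_2$ and $G_2$ there are $26$, $38$ and $68$ triples. These are the numbers found for generic $q$ in \cite{HK2}.
\end{example}

\section{Standard coideal subalgebras}\label{sec:std}

\subsection{A technique of leading terms}
Fix a weight basis $\{f_\alpha\}$ of $U^-$, and write $a\in U$ as $\sum c_\alpha f_\alpha$ with $c_\alpha\in U^{\ge0}$. The \emph{degree} of $a$ is the largest height of an $f_\alpha$ that occurs. The terms of this height form the \emph{leading part}, and their coefficients $c_\alpha$ are the \emph{leading coefficients}.

For functionals $\phi$ on $U^{\ge0}$ and $\psi$ on $U^-$, let $D_{\phi,\psi}$ be $\Delta$ followed by evaluation of $cf\mapsto\phi(c)\psi(f)$ on the second factor. Every coideal is stable under these operators. For $c\in U^{\ge0}$ and $f\in U^-_\mu$,
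\begin{equation}\label{eq:D}
D_{\phi,\varepsilon}(cf)=c_{(1)}\phi(c_{(2)}K_\mu)f,\qquad D_{\varepsilon,\psi}(cf)=c\,D_{\varepsilon,\psi}(f).
\end{equation}
Elements of $K_\kappa U^+_\nu U^-_\mu$ are said to have \emph{right degree} $K_{\kappa+\nu+\mu}$. The projection to a given right degree is one of the operators $D_{\phi,\varepsilon}$.

Let $A$ be a coideal subalgebra, $C=A\cap U^{\ge0}$ and $G=A\cap\Gamma$. Then $A\cap\bfk\Gamma=\bfk G$. Call $a\in A$ \emph{homogeneous} if it has a right degree and is an eigenvector for conjugation by $G$. The homogeneous components of an element of $A$ lie in $A$. Put
\[
Y(A)=\{j\in I\mid A\cap(F_j+U^{\ge0})\ne\emptyset\}.
\]

\begin{lemma}\label{lem:lead}
Let $0\ne a\in A$.
\begin{enumerate}
\item[(a)] The leading coefficients of $a$ lie in $C$.
\item[(b)] There is a non-zero homogeneous $a'\in A$ of the same degree, with leading coefficients in $\bfk G$, whose leading part involves only those $f_\alpha$ that occur in the leading part of $a$.
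\item[(c)] Suppose that $a$ has degree one and leading coefficients in $\bfk G$, and that $F_j$ occurs in $a$. Then $j\in Y(A)$. If also $a\in U^{\le0}$, then $F_j+\lambda K_j\in A$ for some $\lambda$.
\item[(d)] $\dim(A\cap P_i)=N\dim C$ if $i\in Y(A)$, and $A\cap P_i=C$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A leading coefficient $c_\alpha$ equals $D_{\varepsilon,\psi}(a)$, where $\psi$ is dual to $f_\alpha$.

(b) By \eqref{eq:D}, the leading parts of the given degree form a $U^{\ge0}$-comodule whose socle consists of the elements with coefficients in $\bfk\Gamma$. Some $D_{\phi,\varepsilon}$ therefore maps the leading part of $a$ to a non-zero element of the socle. Apply (a) and take a homogeneous component.

(c) Take a homogeneous component in which $F_j$ occurs. If $F_l$ also occurs, then $\alpha_j-\alpha_l\in G$ and $\alpha_j-\alpha_l\perp G$. So $l=j$ by Lemma~\ref{lem:num}. Divide by the coefficient of $F_j$; the result has right degree $K_j$.

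(d) If $A\cap P_i\ne C$, then some $D_{\varepsilon,\psi}$ produces an element of degree one in $A\cap P_i$. So $i\in Y(A)$ by (b) and (c). If $B\in A\cap(F_i+U^{\ge0})$, then (a) and induction on the degree give $A\cap P_i=\bigoplus_{n<N}CB^n$.
\end{proof}

The next lemma is a case of the main result of \cite{HS}. We include a proof in our conventions.

\begin{lemma}\label{lem:HS}
Let $V\subset U^+$ be a $Q$-graded coideal subalgebra that properly contains $U^+[u]$. Then $T_u(E_k)\in V$ for some $k$ with $u\alpha_k>0$.
\end{lemma}
\begin{proof}
If $u=1$, a weight vector of $V$ of least positive height has height one, because $U^+$ is a Nichols algebra.

Let $u=s_iu'>u'$. Then $T_i^{-1}(V)$ is a graded coideal subalgebra of $P_i$. It contains $F_i$ and meets $\Gamma$ trivially. By Lemma~\ref{lem:lead}(d), $V'=T_i^{-1}(V)\cap U^{\ge0}$ has dimension $\dim V/N$, so it properly contains $U^+[u']$. The mirror image of Lemma~\ref{lem:lead}(a), applied to weight vectors, gives $V'\subset U^+$. By induction, $T_{u'}(E_k)\in V'$ for some $k$. Hence $T_u(E_k)\in V$, and its weight $u\alpha_k$ is positive.
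\end{proof}

\begin{lemma}\label{lem:socle}
Let $C=C(u,G)$, and let $b\in U^{\ge0}$ satisfy $\Delta(b)-b\otimes K_\mu\in C\otimes U$. Then every component of $b$ in a space $K_\kappa U^+_\nu$ lies in $C$, lies in $\bfk K_\mu$, or has the form $K_{\mu-\gamma}x$. In the last case $\gamma$ is a positive root, $\mu-\gamma\in G$, $x\in U^+_\gamma\setminus U^+[u]$, and
\begin{equation}\label{eq:x}
\Delta(x)\in x\otimes K_\gamma+U^+[u]\otimes U.
\end{equation}
\end{lemma}
\begin{proof}
Each component $K_\kappa x$, with $x\in U^+_\nu$, satisfies the hypothesis. Suppose that it is not in $C$. The terms of its coproduct in $U\otimes\bfk\Gamma$ give $K_{\kappa+\nu}=K_\mu$. Let $\nu\ne0$. The term $K_\kappa\otimes K_\kappa x$ gives $\kappa\in G$. So $x\notin U^+[u]$, and $\Delta(x)\in x\otimes K_\nu+U^+[u]\otimes U$. It remains to show that $\nu$ is a root.

Extend a reduced word of $u$ to one of the longest element. We find a prefix $u'$, containing the word of $u$, and a next root $\gamma=u'\alpha_k$, such that $x\in U^+[u's_k]\setminus U^+[u']$. Write $x=\sum_{n<N}x_nE_\gamma^n$ with $x_n\in U^+[u']$. By \eqref{eq:LS1}, there is an algebra map
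\[
\pi:U^+[u's_k]\to\bfk[E_\gamma]/(E_\gamma^N)
\]
that fixes $E_\gamma$ and restricts to $\varepsilon$ on $U^+[u']$.

By \eqref{eq:DeltaE}, $(\pi\otimes\id)\Delta$ sends $E_\gamma$ to $E_\gamma\otimes K_\gamma+1\otimes E_\gamma$, and it sends $x_n$ to $1\otimes x_n$. So the coefficient of $E_\gamma$ in the first factor of $(\pi\otimes\id)\Delta(x)$ is $\sum_{n\ge1}a_nx_nK_\gamma E_\gamma^{n-1}$, with all $a_n\in\bfk^\times$. This is non-zero. On the other hand, $(\pi\otimes\id)\Delta(x)\in\pi(x)\otimes K_\nu+1\otimes U$. Hence $E_\gamma$ occurs in $\pi(x)$, and $\nu=\gamma$.
\end{proof}

\subsection{The size of $A_\D$}

\begin{proposition}\label{prop:exist}
Let $\D$ satisfy \textup{(D1)--(D3)}. Then $A_\D$ is a coideal subalgebra. If \textup{(D4)--(D6)} hold, then $A_\D\in\R(u,G)$ and $\dim A_\D=|G|N^{\ell(u)+|\Phi_Y^+|}$. Otherwise $A_\D\cap\Gamma\ne G$.
\end{proposition}
\begin{proof}
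By (D2), $(\alpha_i-\beta_i,\alpha_j+\beta_j)\equiv0\pmod N$ for $i,j\in Y$. Add and subtract the same congruence with $i,j$ interchanged, and use Lemma~\ref{lem:num}(b). We obtain
\[
(\beta_i,\beta_j)=(\alpha_i,\alpha_j),\qquad(\alpha_i,\beta_j)=(\beta_i,\alpha_j).
\]
Let $\beta$ be the linear extension of $\alpha_j\mapsto\beta_j$. Then $u^{-1}\beta$ is an embedding of Dynkin diagrams. Put $\Lambda=\sum_{j\in Y}\mathbb Z(\alpha_j-\beta_j)$, and let $\Lambda^\perp$ be its orthogonal complement in $Q$. Then $\alpha_j+\beta_j\in\Lambda^\perp$.

Let $\tilde U$ be defined like $U$, but with $Q$ in place of $\Gamma$. Steps 1 and 2 apply both to $(U,G)$ and to $(\tilde U,\Lambda)$, as does Lemma~\ref{lem:socle}. Each $B_j$ is a $G$-eigenvector in $U$. In $\tilde U$, it is homogeneous of degree $-\alpha_j$ for the grading by $Q/\Lambda^\perp$.

\emph{Step 1.} Put $C=C(u,G)$. We claim that
\[
B_jC\subset CB_j+C,\qquad\Delta(B_j)\in B_j\otimes K_j+C\otimes U.
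\]
The second inclusion follows from \eqref{eq:DeltaE}. For $j\notin X$, equations \eqref{eq:LS1} and \eqref{eq:LS2} give $B_jx-q^{(\alpha_j,\nu)}xB_j\in C$ for $x\in U^+[u]$ of weight $\nu$. For $j\in X$, the condition $-\alpha_j\in u\Pi$ gives $U^+[u]=U^+[s_ju]\langle E_j\rangle$. We then use \eqref{eq:LS2} for $s_ju$, together with $1-K_j^2\in C$.

So $A_\D$ is a coideal subalgebra. It is filtered by the coideals $A_n=\sum_{k\le n}CB_{j_1}\cdots B_{j_k}$.

\emph{Step 2.} Say that a defining relation $p$ of $U_Y^-$ \emph{lifts} if $p(B)\in A_{\deg p-1}$. Suppose that all relations of degree $<n$ lift. For $k<n$, taking leading parts identifies $A_k/A_{k-1}$ with the degree $k$ part of $CU_Y^-$. In particular, $A_{n-1}\cap U^{\ge0}=C$.

Let $p$ be a relation of degree $n$ and weight $\mu$. The element $a=p(B)\in P_Y$ has degree $<n$, and
\[
\Delta(a)-a\otimes K_\mu\in A_{n-1}\otimes U.
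\]
If $a$ has positive degree, the operators in the proof of Lemma~\ref{lem:lead}(a) show that its leading coefficients lie in $A_{n-1}\cap U^{\ge0}=C$. We can then lower its degree by subtracting an element of $A_{n-1}$, which preserves the displayed property. Hence $p(B)\equiv b\pmod{A_{n-1}}$ for some $b$ satisfying the hypothesis of Lemma~\ref{lem:socle}. Projecting, we may take $b$ to have the same $G$-eigenvalue, respectively the same degree in $Q/\Lambda^\perp$, as $p(B)$.

\emph{Step 3: Serre relations.} We work in $\tilde U$. Let $p=p_{ij}$, $m=1-a_{ij}$, $\mu=m\alpha_i+\alpha_j$ and $n=m+1$. Since $n<N$, all relations of lower degree are Serre relations. Assume that they lift.

A component $K_{\mu-\gamma}x$ of $b$ as in Lemma~\ref{lem:socle} would satisfy $\mu-\gamma\in\Lambda$ and $\mu+\gamma\in\Lambda^\perp$. Then $\gamma-\beta(\mu)\in\Lambda\cap\Lambda^\perp=0$. This is impossible, because $\mu$, and hence $\beta(\mu)$, is not a root. Similarly, $K_\mu$ can occur in $b$ only if $\mu\in\Lambda^\perp$, that is, if $\beta(\mu)=\mu$. Therefore
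\begin{equation}\label{eq:sigma}
p_{ij}(B)\in\sigma_{ij}K_\mu+A_{n-1}
\end{equation}
for a scalar $\sigma_{ij}$, which we take to be zero unless $\beta(\mu)=\mu$.

Suppose $\beta(\mu)=\mu$. If $i,j\in X$, then $\beta(\mu)=-\mu$. If $i\in X$ and $j\notin X$, then $\beta_j=2m\alpha_i+\alpha_j$ is not a root. If $i\notin X$ and $j\in X$, then $m\beta_i=m\alpha_i+2\alpha_j$, which forces $m=2$. If $i,j\notin X$, comparing heights shows that $\beta_i$ and $\beta_j$ are simple. This leaves the three cases below.

In each case, $B_i$ and $B_j$ are also the generators attached to a datum with $Y=\{i,j\}$ and $u\in\{1,s_j\}$. We compute $\sigma_{ij}$ for that smaller datum, and the answer depends only on $B_i$ and $B_j$. Thus, by induction on $n$, the hypothesis on relations of lower degree passes to the smaller datum, and the answer is valid in \eqref{eq:sigma}. Coefficients refer to the decomposition $\tilde U=\bfk Q\otimes U^+\otimes U^-$.

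(i) $a_{ij}=0$, $\beta_i=\alpha_j$ and $\beta_j=\alpha_i$. Directly,
\[
B_iB_j-B_jB_i=q_i^{-2}\bigl(c_jK_jK_i^{-1}-c_iK_iK_j^{-1}+(c_i-c_j)K_iK_j\bigr).
\]
So $\sigma_{ij}=q_i^{-2}(c_i-c_j)$.

(ii) $j\in X$, $a_{ij}=-1$ and $\beta_i=\alpha_i+\alpha_j$. Here $a_{ji}=-1$, because $\beta_i$ and $\alpha_i$ have the same length. Thus $B_i=F_i+c_iK_j^{-1}E'$, where $E'=T_j(E_i)$ is a non-zero multiple of $E_iE_j-q_i^{-1}E_jE_i$. We have
\[
F_iE'-q_iE'F_i\in\bfk E_j,\qquad F_jE'-q_iE'F_j\in\bfk^\times K_j^2E_i.
\]
So only powers of $K_j$ occur as grouplike factors in $A_2$, in $B_i^2F_j$ and in $F_jB_i^2$. In $B_iF_jB_i$, the element $K_\mu=K_i^2K_j$ arises exactly once, from the term $c_iF_iF_jK_j^{-1}E'$, with a non-zero coefficient. Hence $\sigma_{ij}\ne0$.

(iii) $\beta_i=\alpha_i$ and $\beta_j=\alpha_j$. A product of fewer than $n$ factors $B_i,B_j$ involves only $K_\nu$ with $\nu$ of height $<n$. So $\sigma_{ij}$ is the coefficient of $K_\mu$ in $p_{ij}(B)$. Only the summand $t_jK_j$ of $B_j$ contributes to it.

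Write $q,c,t$ for $q_i,c_i,t_i$. Act on a lowest weight vector with generic $K$-eigenvalues, and keep the terms of top degree in these eigenvalues. This gives
\[
\sigma_{ij}=t_j\sum_{l=0}^m(-1)^l\begin{bmatrix}m\\ l\end{bmatrix}_qM_l,
\]
where $M_l$ is the $(0,0)$ entry of $\mathsf B^{m-l}\mathsf K\mathsf B^l$ for the operators
\[
\mathsf B\mathsf e_k=c\,\mathsf e_{k+1}+tq^{2k}\mathsf e_k-q^{2k-2}(k)_{q^2}\mathsf e_{k-1},\qquad\mathsf K\mathsf e_k=q^{(1-m)k}\mathsf e_k.
\]
Reversing paths gives $M_l=M_{m-l}$, so $\sigma_{ij}=0$ for odd $m$. For $m=2$, we have $M_0=t^2-c$ and $M_1=t^2-q^{-1}c$. For $m=4$,
\begin{align*}
M_0&=t^4-(2+q^2)ct^2-(3)_{q^2}\,c(t^2-c),\\
M_1&=t^4-(2+q^2)ct^2-q^{-3}(3)_{q^2}\,c(t^2-c),\\
M_2&=(t^2-c)^2-q^{-3}(1+q^2)^2ct^2+q^{-4}(1+q^2)c^2.
\end{align*}
In both cases, expanding shows
\[
\sigma_{ij}=t_j\prod_{\substack{1\le k<m\\ k\text{ odd}}}\frac{2-q^k-q^{-k}}{1-q^2}\bigl((1-q^2)t^2-(2+q^k+q^{-k})c\bigr).
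\]

Thus (D4)--(D6) say exactly that all $\sigma_{ij}$ vanish.

\emph{Step 4.} We return to $U$. Suppose that some $\sigma_{ij}\ne0$, and choose one of least degree. Then $K_\mu\in A_\D$ by \eqref{eq:sigma}. We have $2\mu=\mu+\beta(\mu)\perp G$, and $\mu=s_i\alpha_j-(-\alpha_i)$ is a difference of distinct roots. So $\mu\notin G$ by Lemma~\ref{lem:num}, and $A_\D\cap\Gamma\ne G$.

Suppose that all $\sigma_{ij}$ vanish. Then the Serre relations lift in $\tilde U$, and hence in $U$. Apply Step 2 in $U$ to the $N$-th power of a root vector, inducting on the degree. Here $K_\mu=1$. A component $K_{-\gamma}x$ of $b$ would satisfy $\gamma\in G$ and $\gamma\perp G$, which is impossible. So these relations lift too. Step 2 now gives $A_\D\cap U^{\ge0}=C$ and $\dim A_\D=\dim C\cdot\dim U_Y^-$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:std}}
For $A\in\R(u,G)$, put $X(A)=\{j\in Y(A)\mid s_ju<u\}$.

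\begin{lemma}\label{lem:shape}
Let $A\in\R(u,G)$ and $j\in Y(A)$.
\begin{enumerate}
\item[(a)] $A$ contains an element $B=F_j+K_{\alpha_j-\gamma}x+tK_j$, where $t=0$ unless $\alpha_j\perp G$. Either $x=0$, or $\gamma$ is a positive root with $\alpha_j-\gamma\in G$ and $\alpha_j+\gamma\perp G$, and $x\in U^+_\gamma\setminus U^+[u]$ satisfies \eqref{eq:x}.
\item[(b)] If $K_j\in A$ or $E_j\in A$, then $K_j,F_j\in A$.
\item[(c)] If $j\in X(A)$, then $-\alpha_j\in u\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Choose a homogeneous $F_j+b\in A$ with $b\in U^{\ge0}$, and put $C=C(u,G)$. Then $\Delta(b)-b\otimes K_j\in C\otimes U$. Apply Lemma~\ref{lem:socle} and discard the components lying in $C$. The orthogonality conditions hold because the element is a $G$-eigenvector. If two roots $\gamma,\gamma'$ occur, then $\gamma-\gamma'\in G$ and $\gamma-\gamma'\perp G$, so they are equal.

(b) If $E_j\in A$, then $BE_j-q_j^2E_jB\in C$, and its component of weight zero is $1-K_j^2$. Since $C$ is graded, $K_j\in A$.

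If $K_j\in A$, then $\alpha_j\not\perp G$, so $t=0$. If $x\ne0$, then $\alpha_j+\gamma\in G$ and $\alpha_j+\gamma\perp G$, contrary to Lemma~\ref{lem:num}. So $B=F_j$.

(c) Put $u'=s_ju$. By (b), the coideal subalgebra $A'=T_j^{-1}(A)$ contains $E_j$, $F_j$, $U^+[u']$ and $s_jG$. By Lemma~\ref{lem:lead}(d), $\dim(A'\cap U^{\ge0})=\dim C$. Hence $V=\langle U^+[u'],E_j\rangle$ has dimension at most $N^{\ell(u)}$. By Lemma~\ref{lem:HS}, $V=U^+[u's_k]$ for some $k$ with $u'\alpha_k>0$. Since $E_j\in V\setminus U^+[u']$, we get $u'\alpha_k=\alpha_j$. So $u\alpha_k=-\alpha_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:std}]
Let $\D$ be standard. By Proposition~\ref{prop:exist}, $A_\D\in\R(u,G)$. Since $A_\D\subset P_Y$, we have $Y(A_\D)=Y$. Also $A_\D\cap(F_j+U^{\ge0})=B_j+C(u,G)$ for $j\in Y$. For $j\notin X$ we have $E_{\beta_j}\notin U^+[u]$, and $K_j\notin G$ if $\beta_j=\alpha_j$. Hence $J(A_\D)=\emptyset$, and $A_\D$ determines $\D$.

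Conversely, let $A\in\R(u,G)$ have $J(A)=\emptyset$. Put $C=C(u,G)$, $Y=Y(A)$ and $X=X(A)$.

\emph{The generators.} For $j\in X$, put $\beta_j=-\alpha_j$. Then $\beta_j\in u\Pi$ and $F_j,K_j\in A$ by Lemma~\ref{lem:shape}.

For $j\in Y\setminus X$, take $B$ as in Lemma~\ref{lem:shape}(a). Then $x\ne0$, since $j\notin J(A)$. Let $x'\in U^+[u]$ have weight $\nu$. By \eqref{eq:LS2}, the element $Bx'-q^{(\alpha_j,\nu)}x'B$ lies in $A\cap U^{\ge0}=C$, and it follows that
\[
xx'-q^{(\gamma,\nu)}x'x\in U^+[u].
\]
So $V=\sum_nU^+[u]x^n$ is a graded subalgebra, and it is a coideal by \eqref{eq:x}. By Lemma~\ref{lem:HS}, some $T_u(E_k)$ with $u\alpha_k>0$ equals $\sum_nx_nx^n$, with weight vectors $x_n\in U^+[u]$.

By the PBW theorem, $T_u(E_k)$ is not in the right ideal of $U^+$ generated by $U^+[u]\cap\ker\varepsilon$. So some $x_n$ is a non-zero scalar, and $u\alpha_k=n\gamma$. Hence $n=1$, and $x\equiv c_jT_u(E_k)\pmod{U^+[u]}$ with $c_j\ne0$. Put $\beta_j=\gamma$ and $t_j=t$. If $t\ne0$, then $\alpha_j-\gamma\in G$ and $\alpha_j-\gamma\perp G$, so $\gamma=\alpha_j$.

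We have found $\D$ satisfying (D1)--(D3) with $A_\D\subset A$. Since $A_\D\cap\Gamma=G$, Proposition~\ref{prop:exist} shows that $\D$ is standard.

\emph{They generate $A$.} Suppose not, and let $n\ge1$ be the least degree of an element of $A\setminus A_\D$. Then
\begin{equation}\label{eq:min}
\text{every element of $A$ of degree $<n$ lies in $P_Y$.}
\end{equation}
By Lemma~\ref{lem:lead}(a), we can subtract an element of $A_\D$ so as to remove all leading terms whose weight is supported on $Y$. The degree is still $n$, by minimality. By Lemma~\ref{lem:lead}(b), there is then $a\in A$ of degree $n$ with leading part
\[
\sum_\mu K_{\kappa-\mu}f_\mu,\qquad 0\ne f_\mu\in U^-_\mu,\quad\kappa-\mu\in G,
\]
where no $\mu$ is supported on $Y$. Lemma~\ref{lem:lead}(c) excludes $n=1$.

Fix one such $\mu$. Choose $j$ with $\partial_j'f_\mu\ne0$, and a functional $\psi$ supported on $U^-_{\mu-\alpha_j}$ with $\psi(\partial'_jf_\mu)\ne0$. Writing $a=\sum c_\alpha f_\alpha$, we have
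\[
D_{\varepsilon,\psi}(a)=\sum_lg_lF_l+b,\qquad g_l\in\bfk G,\quad g_j\ne0,\quad b=\sum_\alpha c_\alpha\psi(f_\alpha).
\]
So $j\in Y$ by Lemma~\ref{lem:lead}(c). Therefore $\mu-\alpha_j$ is not supported on $Y$.

If $\phi$ vanishes on $\bfk\Gamma$, then $D_{\phi,\varepsilon}(a)$ has degree $<n$. By \eqref{eq:min} and \eqref{eq:D}, $b_{(1)}\phi(b_{(2)}K_{\mu-\alpha_j})=0$. This holds for all such $\phi$, so $b\in\bfk\Gamma$. Lemma~\ref{lem:lead}(c) now gives $F_j+\lambda K_j\in A$ for some $\lambda$. Since $J(A)=\emptyset$, we get $E_j\in A$.

The element $aE_j-q^{(\kappa,\alpha_j)}E_ja$ of $A$ has degree $<n$. Its component in $\bfk\Gamma\,U^-_{\mu-\alpha_j}$ comes only from $K_{\kappa-\mu}f_\mu$. This component is non-zero by \eqref{eq:comm}, since $\partial'_jf_\mu\ne0$. This contradicts \eqref{eq:min}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Reductions}
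Let $A\in\R(u,G)$ and $i\in J(A)$. If $F_i\in A$, put $\lambda_i(A)=0$. Otherwise there is a unique $\lambda$ with $F_i+\lambda K_i\in A$; it is non-zero, and we put $\lambda_i(A)=\lambda$. In this case $\alpha_i\perp G$, since otherwise conjugation by $G$ would separate the two summands. Define
\[
\rho_i(A)=f_i(\lambda_i(A))^{-1}(A).
\]

\begin{lemma}\label{lem:step}
\begin{enumerate}
\item[(a)] Let $A\in\R(u,G)$ and $i\in J(A)$. Then $\rho_i(A)\in\R(u',G')$ for a pair with $s_i\star(u',G')=(u,G)$. This step is marked if and only if $\lambda_i(A)\ne0$. Moreover, $i\notin Y(\rho_i(A))$.
\item[(b)] Let $A'\in\R(u',G')$ with $F_i\notin A'$, and suppose that $(u,G)=s_i\star(u',G')$ is defined. Let $\lambda$ be non-zero if this step is marked, and zero otherwise. Then $A=f_i(\lambda)(A')$ lies in $\R(u,G)$, with $i\in J(A)$ and $\lambda_i(A)=\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
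All the algebras in question are coideals, by Lemmas~\ref{lem:T} and~\ref{lem:f}(b). The map $f_i(\lambda)$ preserves $P_i$.

(a) Put $(u',G')=(s_iu,s_iG)$ if $\lambda_i(A)=0$, and $(u',G')=(u,G\times\langle K_i\rangle)$ otherwise. Then $\rho_i(A)\supset C(u',G')$; in the second case this follows from Lemma~\ref{lem:f}(a),(d). By Lemma~\ref{lem:lead}(d),
\[
\dim(\rho_i(A)\cap P_i)=N\dim C(u,G)=\dim C(u',G').
\]
So $\rho_i(A)\cap P_i=C(u',G')$.

(b) The algebra $A'$ contains $E_i$ or $K_i$, but not $F_i$. So $i\notin Y(A')$ by Lemma~\ref{lem:shape}(b). Hence $\dim(A\cap P_i)=\dim C(u',G')=N\dim C(u,G)$. Now $A$ contains $F_i+\lambda K_i$, and it contains $C(u,G)$ as in (a). Lemma~\ref{lem:lead}(d) gives $A\cap U^{\ge0}=C(u,G)$. We have $s_iu>u$, so $i\in J(A)$. If $\lambda\ne0$, then $K_i\notin G$, so $F_i\notin A$.
\end{proof}

Call a word $(i_1,\dots,i_\ell)$ \emph{applicable} to $A$ if $\rho_{i_\ell}\cdots\rho_{i_1}(A)$ is defined. A letter is \emph{marked} if its parameter is non-zero. Each reduction increases $\dim(A\cap U^{\ge0})$, so applicable words have bounded length. By induction from Lemma~\ref{lem:step}(a), we have:
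\begin{itemize}
\item[$(*)$] Suppose that $U^-[z]\subset A\in\R(u,G)$ and $\ell(z^{-1}u)=\ell(z)+\ell(u)$. Then every reduced word of $z$ is applicable, has no marked letter, and leads to $T_{z^{-1}}(A)$.
\end{itemize}

\begin{lemma}\label{lem:braid}
Let $A\in\R(u,G)$ and $i\ne j$, and let $m$ be the order of $s_is_j$. The word $(i,j,i,\dots)$ of length $m$ is applicable if and only if $i,j\in J(A)$. In that case, it leads to the same algebra as the word $(j,i,j,\dots)$ of length $m$.
\end{lemma}
\begin{proof}
If $m=2$, this follows from the facts stated before \eqref{eq:transport}. Let $m>2$. Let $w_{ij}$ be the longest element of $\langle s_i,s_j\rangle$. Put $z=s_js_i\cdots$, of length $m-1$, and define $k$ by $z\alpha_k=\alpha_i$. Thus $w_{ij}=s_iz=zs_k$.

Suppose $i,j\in J(A)$, with parameters $\lambda_i,\lambda_j$. Then $u$ is minimal in the coset $\langle s_i,s_j\rangle u$.

We first show that $\lambda_i\lambda_j=0$. For this we may assume $a_{ij}=-1$. Substituting $F_i+\lambda_iK_i$ and $F_j+\lambda_jK_j$ in $p_{ij}$ gives
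\[
(2-q_i-q_i^{-1})\lambda_i^2\lambda_jK_\mu,\qquad\mu=2\alpha_i+\alpha_j.
\]
If $\lambda_i\lambda_j\ne0$, then $\mu\in G$ and $\mu\perp G$. This contradicts Lemma~\ref{lem:num}, since $\mu=s_i\alpha_j-(-\alpha_i)$.

If $\lambda_i=\lambda_j=0$, apply $(*)$ to $w_{ij}$. By symmetry, it remains to treat $\lambda_i\ne0=\lambda_j$.

The elements $\ad_i^n(F_j)$ generate $U^-[z]$. Indeed, they generate a subalgebra $V\subset U^-[z]$ with $V\langle F_i\rangle=U^-[w_{ij}]$, so $\dim V\ge N^{m-1}$. Formula \eqref{eq:ad} is unchanged when $F_i$ is replaced by $F_i+\lambda_iK_i$. Hence $U^-[z]\subset A$, and $U^-[z]\subset\rho_i(A)$ by Lemma~\ref{lem:f}(d).

By $(*)$, the word $(i,j,\dots)$ is applicable and leads to $T_{z^{-1}}f_i(\lambda_i)^{-1}(A)$. The word of $z$ is applicable to $A$ as well. The resulting algebra $T_{z^{-1}}(A)$ contains $F_k+\lambda_iK_k$, but neither $E_k$ nor $F_k$. So $(j,i,\dots)$ is applicable and leads to $f_k(\lambda_i)^{-1}T_{z^{-1}}(A)$. The two results agree by \eqref{eq:transport}.

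Conversely, suppose that $(i_1,\dots,i_m)=(i,j,\dots)$ is applicable, with successive algebras $A=A_0,\dots,A_m$. We must show $j\in J(A)$. We first locate the marked letters.

Two adjacent letters cannot both be marked. The first would put its $K$ into the algebra, and the root of the second is not orthogonal to it.

A letter in position $1<l<m$ cannot be marked either. Its predecessor would be unmarked, so $E_{i_{l-1}}=E_{i_{l+1}}$ would lie in $A_{l-1}$, and hence in $A_l$. This contradicts $i_{l+1}\in J(A_l)$.

Finally, the first and last letters cannot both be marked. That would force $\alpha_i$ to be orthogonal to $s_{i_2}\cdots s_{i_{m-1}}\alpha_{i_m}$, whereas these roots make the angle $\pi/m$. Three cases remain.
\begin{itemize}
\item No letter is marked. Then $A\supset U^-[w_{ij}]\ni F_j$. Also $\ell(w_{ij}u)=m+\ell(u)$, so $s_ju>u$.
\item Only the first letter is marked. Then $A_1\supset U^-[z]$, so $F_j\in A$ by Lemma~\ref{lem:f}(d). Also $s_ju>u$, because $j\in J(A_1)$ and a marked step does not change $u$.
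\item Only the last letter is marked. Then $T_{i_1}^{-1}\cdots T_{i_{m-1}}^{-1}$ maps $A_{m-1}$ to $A$. It maps $E_{i_m},F_{i_m},K_{i_m}$ to $E_j,F_j,K_j$.
\end{itemize}
In each case $j\in J(A)$.
\end{proof}

\subsection{Classification of $\R$}

\begin{proposition}\label{prop:R}
The map $(\D,v,\lambda)\mapsto f_v(\lambda)(A_\D)$ is a bijection from the set of triples satisfying \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} onto $\R$. The image of a triple lies in $\R(v\star(u,G))$.
\end{proposition}
\begin{proof}
Let $A\in\R$. By Lemma~\ref{lem:braid}, the set of applicable words is closed under braid moves, and braid moves do not change the resulting algebra. By Lemma~\ref{lem:step}(a), no applicable word contains two equal adjacent letters. By Tits' word property \cite[Theorem 3.3.1]{BjB}, all applicable words are therefore reduced.

Any two maximal applicable words are related by braid moves. We prove this by induction on the largest length of an applicable word. If they start with the same letter, the induction hypothesis applies. If they start with $i\ne j$, compare each with a maximal continuation of the corresponding word in Lemma~\ref{lem:braid}.

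Hence the maximal applicable words are exactly the reduced words of a single element $v=v(A)$. They all lead to the same algebra, which is $A_\D$ for a unique standard datum $\D$ by Theorem~\ref{thm:std}. In particular,
\begin{equation}\label{eq:J}
J(A)=\{i\mid s_iv<v\}.
\end{equation}
By Lemma~\ref{lem:step}(a), no reduced word of $v$ ends in a letter of $Y$, so $v\in W^Y$. Reducing along the fixed word of $v$ yields $\lambda$ satisfying (2), with $A=f_v(\lambda)(A_\D)$.

Next we show, by induction on $\ell(v)$, that
\begin{equation}\label{eq:X}
i\in X(A)\quad\Longrightarrow\quad v^{-1}\alpha_i=\alpha_l\ \text{ for some }l\in Y.
\end{equation}
This is clear if $v=1$. Otherwise take $j\in J(A)$, and let $A\in\R(u_1,G_1)$. Recall that $E_i,F_i,K_i\in A$.

If $\lambda_j(A)\ne0$, then $\alpha_j\perp G_1$, so $a_{ij}=0$. Then $i\in X(\rho_j(A))$, and the induction hypothesis applies.

If $\lambda_j(A)=0$, define $z$ and $k$ as in the proof of Lemma~\ref{lem:braid}; the definition also makes sense for $m=2$. Then $U^-[z]\subset A$. Each $\gamma\in\Phi(z)$ has the form $a\alpha_i+a'\alpha_j$ with $a'>0$. By Lemma~\ref{lem:shape}(c), $u_1^{-1}\alpha_i$ is minus a simple root. The root $u_1^{-1}\alpha_j$ is positive and different from that simple root. Hence $u_1^{-1}\gamma>0$, and $(*)$ applies to $z$. Thus $v=z\,v(T_{z^{-1}}A)$ and $k\in X(T_{z^{-1}}A)$. The induction hypothesis gives \eqref{eq:X}.

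It remains to show the following for every admissible triple. The algebra $A=f_v(\lambda)(A_\D)$ lies in $\R(v\star(u,G))$, and it reduces back to $A_\D$ along the word of $v$ with parameters $\lambda$. We prove this for all reduced words, by induction on the length.

Write $v=s_iv'$, and let $A'$ be the algebra obtained from the rest of the word. By induction, $A'\in\R$ and $v(A')=v'$. We have $i\notin J(A')$ by \eqref{eq:J}. If $i\in X(A')$, then \eqref{eq:X} gives $v=v's_l$ with $l\in Y$, contrary to $v\in W^Y$. Therefore $F_i\notin A'$, and Lemma~\ref{lem:step}(b) completes the induction.
\end{proof}

\subsection{The general case}

\begin{corollary}\label{cor:borel}
Every coideal subalgebra of $U^{\le0}$ can be written uniquely as $f_v(\lambda)(C(u,G))$, where $v\star(u,G)$ has the form $(1,H)$ and $\lambda\in Z(v,u)$. Every such algebra is a coideal subalgebra of $U^{\le0}$ and meets $\Gamma$ in $H$. The automorphism $f_v(\lambda)T_u$ preserves $U^{\le0}$.
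\end{corollary}
\begin{proof}
Suppose $v\star(u,G)=(1,H)$. By Lemma~\ref{lem:f}(c), each step from $(u',G')$ to $(u'',G'')$ maps $T_{u'}(U^{\le0})$ onto $T_{u''}(U^{\le0})$. So $f_v(\lambda)$ maps $T_u(U^{\le0})$ onto $U^{\le0}$.

A coideal subalgebra of $U^{\le0}$ lies in some $\R(1,H)$. By Proposition~\ref{prop:R}, it suffices to show that $A_\D\subset T_u(U^{\le0})$ if and only if $Y=\emptyset$. We always have $C(u,G)\subset T_u(U^{\le0})$. If $j\in X$, then $T_u^{-1}(F_j)$ has positive weight. If $j\in Y\setminus X$, then $T_u^{-1}(B_j)$ has a non-zero component of the positive weight $u^{-1}\beta_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the mirror image of Corollary~\ref{cor:borel}, and recall that $T_y^{-1}(U^+[y])=U^-[y^{-1}]$. The coideal subalgebras of $U^{\ge0}$ are then, without repetition, the algebras
\[
C=h(C(y,H)),\qquad h=e_w(\lambda')T_y^{-1},
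\]
where $(y,H,w,\lambda')$ satisfies (3). Moreover, $h$ preserves $U^{\ge0}$, and $C\cap\Gamma=H'$.

Let $B$ be a subalgebra containing $C(y,H)$. Apply the factors of $h$ to $B$ one at a time. At each stage, the image of $C(y,H)$ contains the element $E_i$, $F_i$ or $K_i$ required by Lemma~\ref{lem:T}, or by the mirror image of Lemma~\ref{lem:T} or Lemma~\ref{lem:f}(b). So $B$ is a coideal if and only if $h(B)$ is a coideal.

Since $h$ preserves $U^{\ge0}$, it therefore maps $\R(y,H)$ bijectively onto the set of coideal subalgebras $A$ with $A\cap U^{\ge0}=C$. Every coideal subalgebra belongs to exactly one of these sets. Proposition~\ref{prop:R} parametrizes $\R(y,H)$, and the theorem follows.
\end{proof}

\section{Remarks}\label{sec:rem}

\subsection{The dual Hopf algebra}
By results of Masuoka \cite{Ma} and Skryabin \cite{Sk}, the map $A\mapsto(U/A^+U)^*$, where $A^+=A\cap\ker\varepsilon$, is a bijection from the coideal subalgebras of $U$ to those of $U^*$. The image of $A$ has dimension $\dim U/\dim A$. So Theorem~\ref{thm:main} also parametrizes the coideal subalgebras of the small quantized coordinate algebra $\overline{U}_q(\g)^*$. For $SL_2$, presentations of these dual algebras are given in \cite{SS}; we do not determine presentations in higher rank.

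\subsection{The bound on the order of $q$}

\begin{proposition}
If $r\ge1$ and $N=2r+1$, then $U$ has a coideal subalgebra that is not of the form given in Theorem~\ref{thm:main}.
\end{proposition}
\begin{proof}
Choose $i,j$ joined by an edge of multiplicity $r$, and put $\mu=\alpha_i-\alpha_j$. Then $(\mu,\mu)=2N$, so $x=E_i+K_\mu E_j$ is an eigenvector for conjugation by $K_\mu$. Also
\[
\Delta(x)=x\otimes K_i+1\otimes E_i+K_\mu\otimes K_\mu E_j.
\]
Hence $A=\langle K_\mu,x\rangle$ is a coideal subalgebra of $U^{\ge0}$. It is graded by height, and its part of height one is $\bfk\langle K_\mu\rangle x$. So it contains no element $E_l+\lambda K_l$.

An algebra in the list of Theorem~\ref{thm:main} contains such an element if $w\ne1$. If $w=1$, it is either a group algebra or is not contained in $U^{\ge0}$.
\end{proof}

For simple $\g$, the odd orders $N>1$ left untreated are $N=3$ in the simply laced types other than $A_1$, and $N=3,5$ in types $B$, $C$ and $F_4$. In type $G_2$ they are $N=5,7$ and the multiples of $3$. We make no claim about even orders or about generic $q$.

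\begin{thebibliography}{99}
\bibitem{BS} H.~Bao and T.~Sale, \emph{Quantum symmetric pairs at roots of $1$}, arXiv:1910.04393.
\bibitem{BB} P.~Baseilhac and S.~Belliard, \emph{Generalized $q$-Onsager algebras and boundary affine Toda field theories}, arXiv:0906.1215.
\bibitem{BjB} A.~Bj\"orner and F.~Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.
\bibitem{EL} S.~Evens and J.-H.~Lu, \emph{On the variety of Lagrangian subalgebras, II}, Ann. Sci. \'Ecole Norm. Sup. 39 (2006).
\bibitem{HK1} I.~Heckenberger and S.~Kolb, \emph{Right coideal subalgebras of the Borel part of a quantized enveloping algebra}, arXiv:0910.3505.
\bibitem{HK2} I.~Heckenberger and S.~Kolb, \emph{Homogeneous right coideal subalgebras of quantized enveloping algebras}, arXiv:1109.3986.
\bibitem{HS} I.~Heckenberger and H.-J.~Schneider, \emph{Right coideal subalgebras of Nichols algebras and the Duflo order on the Weyl groupoid}, Israel J. Math. 197 (2013).
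\bibitem{Ja} J.~C.~Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.
\bibitem{KS} V.~Kharchenko and A.~V.~Lara Sagahon, \emph{Right coideal subalgebras in $U_q(\mathfrak{sl}_{n+1})$}, arXiv:0710.2143.
\bibitem{Ko} S.~Kolb, \emph{Quantum symmetric Kac--Moody pairs}, Adv. Math. 267 (2014).
\bibitem{LV} S.~Lentner and K.~Vocke, \emph{On Borel subalgebras of quantum groups}, arXiv:1905.05867.
\bibitem{Le} G.~Letzter, \emph{Coideal subalgebras and quantum symmetric pairs}, in: New directions in Hopf algebras, MSRI Publ. 43, 2002.
\bibitem{LS} S.~Levendorskii and Y.~Soibelman, \emph{Algebras of functions on compact quantum groups, Schubert cells and quantum tori}, Comm. Math. Phys. 139 (1991).
\bibitem{Lu90} G.~Lusztig, \emph{Quantum groups at roots of $1$}, Geom. Dedicata 35 (1990).
\bibitem{Lu} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{MR} R.~Marsh and K.~Rietsch, \emph{Parametrizations of flag varieties}, Represent. Theory 8 (2004).
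\bibitem{Ma} A.~Masuoka, \emph{Freeness of Hopf algebras over coideal subalgebras}, Comm. Algebra 20 (1992).
\bibitem{Mu} E.~M\"uller, \emph{Some topics on Frobenius--Lusztig kernels, I}, J. Algebra 206 (1998).
\bibitem{RV} V.~Regelskis and B.~Vlaar, \emph{Quasitriangular coideal subalgebras of $U_q(\g)$ in terms of generalized Satake diagrams}, arXiv:1807.02388.
\bibitem{SS} K.~Shimizu and R.~Sugitani, \emph{Coideal subalgebras of quantum $SL_2$ at roots of unity}, arXiv:2410.10064.
\bibitem{Sk} S.~Skryabin, \emph{Projectivity and freeness over comodule algebras}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem{SZ} J.~Song and W.~Zhang, \emph{Representations of quantum symmetric pairs at roots of unity}, arXiv:2601.19670.
\bibitem{Vo} K.~Vocke, \emph{On right coideal subalgebras of quantum groups}, arXiv:1804.10007.
\end{thebibliography}

\end{document}
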